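\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,esint,hyperref}
\numberwithin{equation}{section}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[proposition]{Remark}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{example}[proposition]{Example}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\DF}{DF}
\DeclareMathOperator{\W}{W}
\DeclareMathOperator{\AM}{AM}
\DeclareMathOperator{\MA}{MA}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\Real}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
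\newcommand{\pr}{\mathbb{P}}
\newcommand{\X}{\mathcal{X}}
\renewcommand{\H}{\mathcal{H}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Dg}{\mathfrak{D}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\z}{\mathfrak{z}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\hor}{\mathrm{hor}}
\renewcommand{\phi}{\varphi}

\title[Optimal degenerations of fibrations]{Optimal degenerations of fibrations and sharp lower bounds for optimal symplectic connections}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Dervan and Sektnan bounded the $L^1$-norm of the optimal symplectic connection operator from below by the weights of fibration degenerations. They deduced that a fibration admitting an optimal symplectic connection is semistable. We prove the sharp form of this theorem: an equality of Atiyah--Bott type, valid for every exponent $1\leq r\leq\infty$, with no hypothesis on the automorphism groups of the fibres. In particular, a fibration is semistable if and only if it admits approximate optimal symplectic connections.

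An unstable fibration has an optimal degeneration, unique up to scale away from codimension two in the base. It determines the infimum of every $L^r$-norm of the operator, and a single heat flow realises all of these infima.
\end{abstract}

\maketitle

\section{Introduction}

An unstable vector bundle on a Riemann surface has no Hermite--Einstein metric, and Atiyah and Bott measured exactly how far it is from having one \cite{AB}. The infimum of the Yang--Mills energy is computed by the largest normalised weight of a degeneration of the bundle, and the Harder--Narasimhan filtration provides the best degeneration. The same holds in higher dimensions \cite{DW,sibley,jacob}. For polarised manifolds, with the Calabi energy replacing the Yang--Mills energy, Donaldson proved one inequality and conjectured equality \cite{Do05}. Xia proved a version for geodesic rays \cite{xia}, and Hisamoto has recently given a proof of the conjecture \cite{hisamoto26}.

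Fibrations lie between these two theories. Let $\pi:(X,H)\to(B,L)$ be a holomorphic submersion of projective manifolds with connected fibres, with $L$ ample and $H$ relatively ample. Write $\K$ for the set of closed $(1,1)$-forms in $c_1(H)$ which restrict to a constant scalar curvature K\"ahler (cscK) metric on each fibre. To $\omega\in\K$, Dervan and Sektnan attach a fibrewise holomorphy potential $p(\eta)$, and they call $\omega$ an \emph{optimal symplectic connection} when $p(\eta)=0$ \cite{DS1}. To a fibration degeneration $\X$ they attach two weights, $\W_0(\X)\geq0$ and $\W_1(\X)$. The fibration is \emph{semistable} if $\W_1\geq0$ on the set $\Dg$ of degenerations with $\W_0=0$. Assuming that $\dim\Aut(X_b,H_b)$ is constant, their main theorem \cite[Theorem 1.2]{DS2} states, up to normalising constants, that
\begin{equation}\label{eq:DS}
\inf_{\omega\in\K}\|p(\eta)\|_1\ \geq\ \sup_{\X\in\Dg}\frac{-\W_1(\X)}{\|\X\|_\infty}.
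\end{equation}

This paper proves the full Atiyah--Bott theorem in this setting. Our only assumption, in force throughout, is that $\K$ is non-empty. We obtain the following.
\begin{enumerate}[(i)]
\item We replace \eqref{eq:DS} by an equality, for every pair of conjugate exponents.
\item We construct the optimal degeneration of an unstable fibration, and prove that it is unique.
\item We compute the infimum of every $L^r$-norm of $p(\eta)$, by means of a flow.
\end{enumerate}

\subsection{Sharp lower bounds}
All norms are taken with respect to probability measures. Let $r,q\in[1,\infty]$ satisfy $1/r+1/q=1$. The function $p(\eta)$ is a section of the bundle $E\to B$ of real holomorphy potentials of fibrewise mean zero. The norm on $E_b$ dual to the $L^q$-norm is
$$|\theta|_r^*=\max\Big\{\fint_{X_b}\theta y\ :\ y\in E_b,\ \|y\|_q\leq1\Big\}.$$
For a section $\theta$ of $E$, we let $\|\theta\|_r^*$ be the $L^r(B)$-norm of $|\theta|^*_r$. Thus
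$$\|\theta\|_r^*\leq\|\theta\|_r,\qquad \|\theta\|_2^*=\|\theta\|_2 .$$
We let $\|\X\|_q$ be the $L^q$-norm of the test configuration that $\X$ induces on a general fibre.

\begin{theorem}\label{thm:main}
For every $1\leq r\leq\infty$,
$$\inf_{\omega\in\K}\|p(\eta)\|_r^*\ =\ \sup_{\X\in\Dg}\frac{-\W_1(\X)}{\|\X\|_q}.$$
\end{theorem}

The supremum is over degenerations with $\W_1<0$, all of which have positive norm, and is zero if there are none. Already the inequality $\geq$ gives the extension of \eqref{eq:DS} to other norms that is asked for in \cite[Section 4.3]{DS2}. The equality also tells us which analytic condition corresponds to semistability. To state this, we note that $\g=E\otimes\C$ is naturally a holomorphic vector bundle.

\begin{corollary}\label{cor:semistable}
The following are equivalent.
\begin{enumerate}[(i)]
\item The fibration is semistable.
\item For every $\varepsilon>0$ there is an $\omega\in\K$ with $\sup_X|p(\eta)|<\varepsilon$.
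\item The bundle $\g$ is slope semistable, and $\W_1$ vanishes on product degenerations.
\end{enumerate}
\end{corollary}

For projectivised vector bundles, the equivalence of (i) and (iii) is in \cite[Section 2.5]{DS2}.

\subsection{Optimal degenerations}
In Section \ref{sec:HN} we define a section $\xi$ of $E$, the \emph{Harder--Narasimhan potential}, outside a subset of $B$ of codimension at least two. Its distribution is the same on every fibre. Any positive multiple $c\xi$ which generates $\C^*$-actions on the fibres defines a fibration degeneration $\X_{c\xi}$, and we show that such multiples exist.

\begin{theorem}\label{thm:optimal}
Suppose the fibration is not semistable. Then for $r=2$ the supremum in Theorem \ref{thm:main} is attained by $\X_{c\xi}$. The normalisation of any other maximiser is isomorphic to some $\X_{c\xi}$ over the complement of a subset of codimension at least two in $B$.
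\end{theorem}

Neither $\W_1$ nor the norms detect modifications of a normal degeneration in codimension two, so this is the natural uniqueness statement. The potential $\xi$ also computes the ordinary norms of $p(\eta)$.

\begin{theorem}\label{thm:convex}
For every convex function $\Phi:\R\to\R$ and every $1\leq r\leq\infty$,
$$\inf_{\omega\in\K}\fint_X\Phi(p(\eta))=\fint_X\Phi(\xi),\qquad \inf_{\omega\in\K}\|p(\eta)\|_r=\|\xi\|_r .$$
All of these infima, and those of Theorem \ref{thm:main}, are limits along a heat flow on $\K$ which exists for all time from any initial metric. The inequality \eqref{eq:DS} is strict for every fibration which is not semistable.
\end{theorem}

\begin{example}
Let $X=\pr(V)$, where $V=\pi_*\mathcal O(1)$ has Harder--Narasimhan slopes $\mu_0,\dots,\mu_m$ with mean $\mu$. Then $\xi=2(m+1)\sum_i(\mu_i-\mu)|z_i|^2/|z|^2$ on each fibre, so
$$\inf_\omega\|p(\eta)\|_2^2=\frac{4(m+1)}{m+2}\sum_i(\mu_i-\mu)^2.$$
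If $m=1$ and $d=|\mu_0-\mu_1|$, the two sides of \eqref{eq:DS} are $d$ and $2d/3$.
\end{example}

We also obtain a statement about all K\"ahler metrics on $X$ in adiabatic classes. Let $\alpha$ be the Weil--Petersson form on $B$.

\begin{corollary}\label{cor:calabi}
Suppose $S(\omega_B)-\Lambda_{\omega_B}\alpha$ is constant for some K\"ahler metric $\omega_B\in c_1(L)$. Then
$$\lim_{j\to\infty}\ j\inf_{\Omega\in c_1(jL+H)}\|S(\Omega)-\bar S\|_2=\|\xi\|_2,$$
where $\bar S$ is the average scalar curvature.
\end{corollary}

\subsection{Earlier work and outlook}
Hallam strengthened the semistability theorem of \cite{DS2} to polystability with respect to product-type degenerations \cite{hallam}, and Hattori refined the stability notion \cite{hattori}. For isotrivial fibrations, McCarthy related optimal symplectic connections to Hermite--Einstein connections on principal bundles \cite{mccarthy}. Our Proposition \ref{prop:curvature} carries this idea over to families in which the fibres and their automorphism groups vary. Finski has proved lower bounds, sharp in $L^1$, for a different quantity: the horizontal mean curvature of an arbitrary relatively K\"ahler metric \cite{finski1,finski2}. That problem is governed by the direct images $\pi_*H^k$, and involves neither the Ricci curvature nor $\W_1$. For vector bundles, the $L^\infty$ form of the Atiyah--Bott formula is due to Li--Zhang--Zhang \cite{LZZ}.

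We do not discuss when the infima are attained, which is the subject of \cite[Conjecture 1.3]{DS2}. Nor do we treat Ortu's equation for fibrations with K-semistable fibres \cite{ortu1}, for which local existence results are known \cite{ortu2,OS}. We expect that Corollary \ref{cor:calabi} holds over any base, after adding the infimum of the twisted Calabi energy of $B$ to the square of its right hand side, but we do not prove this.

\subsubsection*{Outline}
Section \ref{sec:metrics} fixes definitions and expresses $p(\eta)$ through the curvature of $\g$. Section \ref{sec:HN} constructs $\xi$, the associated degenerations and the flow. Section \ref{sec:bound} proves the lower bound and uniqueness, and then the results above.

\subsection*{Notation}
We write $n=\dim B\geq1$, $m\geq 1$ for the dimension of the fibres, and $N=m+n$. We set $dd^c=\frac{i}{2\pi}\partial\bar\partial$, and normalise Ricci forms to represent first Chern classes. A K\"ahler metric $\omega_B\in c_1(L)$ is fixed, and $\Lambda=\Lambda_{\omega_B}$. The slope of a sheaf $F$ on $B$ is $n\,c_1(F).L^{n-1}/(\rk F\cdot L^n)$. The symbol $\fint$ denotes an average, taken on $X$ with respect to $\omega^m\wedge\omega_B^n$ unless a K\"ahler metric is specified. On a fibre, $\langle f,g\rangle=\fint f\bar g$.

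\section{Fibrewise cscK metrics and stability}\label{sec:metrics}

\subsection{Optimal symplectic connections}
A relatively K\"ahler form $\omega\in c_1(H)$ splits $TX$ into vertical and horizontal parts. It also induces a metric on $-K_{X/B}$, with curvature form $\rho$. Let $\Delta=-\Lambda_{\omega_b}dd^c$ be the fibrewise Laplacian, and set
$$\eta=\Lambda\rho_\hor+\Delta\Lambda\omega_\hor .$$
This is the function used in \cite{DS1,DS2}, since the symplectic curvature appearing there differs from $\omega_\hor$ by a form on $B$. For $\omega\in\K$ and $\phi\in C^\infty(X)$, we have \cite[Section 4]{DS1}
\begin{equation}\label{eq:expansion}
S(j\omega_B+\omega+j^{-1}dd^c\phi)=\hat S+j^{-1}\big(S(\omega_B)+\eta-\mathcal D^*\mathcal D\phi\big)+O(j^{-2}).
\end{equation}
Here $\hat S$ is the scalar curvature of the fibres and $\mathcal D^*\mathcal D$ is their Lichnerowicz operator. The fibrewise mean of $\eta$ is $-\Lambda\alpha$, for every $\omega\in\K$ \cite[Section 2.2]{DS2}.

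\subsection{Fibration degenerations}
Let $\E$ be a $\C^*$-equivariant coherent sheaf on $B\times\C$, flat over $\C$, with general fibre $\pi_*H^k$ for some $k\gg0$. The associated \emph{fibration degeneration} $\X$ is the closure of $X\times\C^*$ in $\pr(\E)$, with the $\Q$-line bundle $\H=\frac1k\mathcal O(1)$. We use the same letters for the usual compactification over $\pr^1$.

We scale the Donaldson--Futaki invariant as in \cite{BHJ17}. Thus for a normal test configuration $(\mathcal Y,\mathcal L)$ of an $N$-dimensional polarised manifold $(Y,L_Y)$,
$$L_Y^N\cdot\DF(\mathcal Y,\mathcal L)=K_{\mathcal Y/\pr^1}.\mathcal L^N+\frac{\bar S}{N+1}\mathcal L^{N+1}.$$
Define the weights by
$$\DF(\X,jL+\H)=\W_0(\X)+j^{-1}\W_1(\X)+O(j^{-2}).$$
On $\Dg=\{\W_0=0\}$, our $\W_1$ is a fixed positive multiple of that of \cite{DS2}. The weight $\W_0$ is the Donaldson--Futaki invariant of the general fibre $\X_b$ \cite[Section 2.5]{DS2}. As cscK manifolds are K-polystable \cite{BDL20}, we have $\W_0\geq0$, and the general fibre of a normal $\X\in\Dg$ is a product test configuration.

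Twisting the action on $\H$ by a rational character, we always arrange that the Duistermaat--Heckman measure of the general $\X_b$ has mean zero, that is, $\H_b^{m+1}=0$. Then $\|\X\|_q$ is the $L^q$-norm of the identity function of $\R$ with respect to this measure. The normalisation of $\X$ is again a fibration degeneration, as one sees by pushing forward a high power of $\H$ to $B\times\C$. Normalising does not increase $\DF$ and does not change Duistermaat--Heckman measures \cite[Section 3]{BHJ17}. So it preserves $\Dg$ and the norms, and does not increase $\W_1$ on $\Dg$.

For normal $\X\in\Dg$, expanding the intersection formula gives
\begin{equation}\label{eq:W1}
\W_1(\X)=\frac{n}{(m+1)\,L^n.H^m}\ L^{n-1}.\Big(\frac{\hat S}{m+2}\H^{m+2}+K_{\X/B\times\pr^1}.\H^{m+1}\Big).
\end{equation}
Let $C\subset B$ be a general complete intersection curve cut out by multiples of $L$. The restriction $\X_C$ is normal by Bertini's theorem, and adjunction gives
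\begin{equation}\label{eq:restrict}
\W_1(\X)=n\W_1(\X_C).
\end{equation}

\begin{lemma}\label{lem:futaki}
Suppose the central fibre $\X_0$ is smooth over $B$ and carries an $S^1$-invariant fibrewise cscK form $\omega^0\in c_1(\H|_{\X_0})$. Suppose the action has a Hamiltonian $x$ of fibrewise mean zero. Then $\X\in\Dg$ and $\W_1(\X)=-\fint_{\X_0}x\,\eta(\omega^0)$.
\end{lemma}

\begin{proof}
The action is vertical, so $x$ is also a Hamiltonian for $j\omega_B+\omega^0$. For a smooth central fibre, $\DF$ is the Futaki invariant $-\fint x(S-\bar S)$ of this metric \cite[Section 2.2]{Do02}. Now apply \eqref{eq:expansion}, and note that $x$ is orthogonal to functions on $B$.
\end{proof}

\subsection{The bundle of holomorphy potentials}
Fix $\omega\in\K$, and a hermitian metric $h$ on $H$ with curvature $\omega$. An infinitesimal automorphism of $(X_b,H_b)$ acts on sections of $H_b$ as $\nabla_{v_f}+f$. Here $f$ is a complex holomorphy potential, and $v_f$ is the vector field of type $(1,0)$ with $\bar\partial f=-2\pi i\,\iota_{v_f}\omega_b$. We identify the automorphism with $f$. The bracket is then
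$$[f,g]=v_f(g)-v_g(f),$$
a multiple of the Poisson bracket, and we use it for arbitrary functions. By the Matsushima--Lichnerowicz theorem, the holomorphy potentials are closed under conjugation. For a real one, $[f,\cdot]=v_f-\bar v_f$ is $i$ times a Killing field, and so is self-adjoint.

A holomorphic family of infinitesimal automorphisms over $U\subset B$ gives a vertical holomorphic vector field $v$ on $X_U$ and a potential $f$. The potential of the natural lift of $v$ to $-K_{X/B}$ is $\Delta f$. So on the total space $X_U$,
\begin{equation}\label{eq:equivariant}
\bar\partial f=-2\pi i\,\iota_v\omega,\qquad \bar\partial\Delta f=-2\pi i\,\iota_v\rho .
\end{equation}
That is, $\omega+f$ and $\rho+\Delta f$ are closed under $\bar\partial+2\pi i\iota_v$. Changing $h$ alters them by exact terms. Hence fibre integrals of polynomials in these forms are holomorphic on $U$. By the same argument on a single fibre, they are independent of $h$; compare \cite{FM}. This applies to each moment $\fint_{X_b}f^d$. For $\omega\in\K$ it also applies to $\fint_{X_b}f\Delta f$, because
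\begin{equation}\label{eq:Q}
\int_{X_b}(\rho+\Delta f)(\omega+f)^{m+1}=(m+1)\int_{X_b}\Big(f\Delta f+\frac{\hat S}{2}f^2\Big)\omega^m .
\end{equation}

Let $B^\circ\subset B$ be the Zariski open set on which $\dim\Aut(X_b,H_b)$ is minimal.

\begin{proposition}\label{prop:bundle}
The holomorphy potentials of mean zero over $B^\circ$ extend to a holomorphic bundle $\g\to B$ of Lie algebras, independent of $\omega$. Each $\g_b$ consists of holomorphy potentials on $X_b$ and is closed under conjugation.
\end{proposition}

\begin{proof}
Embed $X$ in $\pr(V)$, where $V=\pi_*H^k$ and $k\gg0$. The infinitesimal automorphisms of $(X_b,H_b)$ form the kernel at $b$ of the bundle map $\End V\to\Hom(I_d,\pi_*H^{kd})$, where $I_d$ is the bundle of equations of degree $d\gg0$. Over $B^\circ$, these kernels define an algebraic section of a Grassmann bundle of $\End V$.

Conjugating a potential corresponds to taking the adjoint for the $L^2$-metric on $V$, and this metric is continuous on all of $B$. So each fibre of the closure of our section consists of subspaces closed under adjoints. Such subspaces form a totally real submanifold of the Grassmannian, and a projective variety contained in a totally real submanifold is finite. By Zariski's main theorem, the section extends over $B$. The resulting subbundle consists of algebras of infinitesimal automorphisms and contains the constants. The mean is a holomorphic linear form on it, and $\g$ is its kernel.
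\end{proof}

Let $E\subset\g$ be the bundle of real potentials, let $p$ be the fibrewise orthogonal projection onto $\g$, and write
$$\theta=p(\eta)\in C^\infty(E).$$
Over $B^\circ$ these are the objects of \cite{DS2}, and the complement of $B^\circ$ has no effect on $L^r$-norms. Each $\g_b$ is reductive, so $\g=\z\oplus\s$, with $\z$ the centre and $\s$ semisimple.

\begin{example}
Let $\Sigma$ be a curve of genus at least two, let $B=\operatorname{Pic}^0(\Sigma)$, and let $\mathcal P\to\Sigma\times B$ be a Poincar\'e bundle. Take $X=\pr(\mathcal O\oplus\mathcal P)$, with $H$ the sum of $\mathcal O(1)$ and an ample bundle on $\Sigma$. The flat metrics on the $\mathcal P_b$ and the hyperbolic metric on $\Sigma$ give an element of $\K$. The automorphism group of $X_b$ has dimension three at $b=0$ and one elsewhere.
\end{example}

For a tangent vector $u$ to $B$ with horizontal lift $u^\sharp$, set $D_uf=u^\sharp(f)$. Write $D=D'+D''$ for the decomposition into types. Define
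$$A=2\,p\circ\Delta:\g\to\g .$$

\begin{lemma}\label{lem:connection}
The operator $D$ is the Chern connection of the $L^2$-metric on $\g$. Its parallel transport is induced by symplectomorphisms between the fibres. The endomorphism $A$ is parallel, positive and independent of $\omega\in\K$. It preserves $\z$ and is a scalar on each simple ideal.
\end{lemma}

\begin{proof}
By \eqref{eq:equivariant}, holomorphic sections satisfy $D''f=0$. So $D''$ preserves smooth sections of $\g$ and defines the holomorphic structure. By conjugation, $D'$ preserves them too. Horizontal transport is symplectic because $\omega$ is closed, so $D$ preserves the metric and the bracket.

The bilinear form $\fint g\Delta f$ is holomorphic by \eqref{eq:Q}, and it is real, so it is parallel. Together with $\fint fg$ it determines $A$, and both forms are independent of $\omega$. Finally, Killing fields commute with $\Delta$ and $p$. So $A$ commutes with the adjoint action, and Schur's lemma applies.
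\end{proof}

\subsection{Curvature}
Let $R$ be the curvature of $D$. Let $\Box=\frac{i}{4\pi}\Lambda(D'D''-D''D')$ be the connection Laplacian, which on functions is $\Lambda dd^c$.

We twice use the following remark. Suppose a section $g$ of $\g$ has vanishing one-jet at $b$. Writing $g$ in a local frame, we see that along $X_b$ the forms $dd^cg$ and $dd^c\Delta g$ are horizontal, and
\begin{equation}\label{eq:jet}
\Lambda dd^cg=\Box g=\tfrac{i}{2\pi}\Lambda D'D''g,\qquad \Lambda dd^c\Delta g=\Delta\Box g .
\end{equation}

\begin{proposition}\label{prop:curvature}
We have $\frac{i}{2\pi}\Lambda R=\ad(A^{-1}\theta)$, and $\z$ is flat.
\end{proposition}

\begin{proof}
Put $\gamma=\Lambda\omega_\hor$. Extend a given element of $E_b$ to a local holomorphic section $f$ with $Df=0$ at $b$. Set $Y=v_f-\bar v_f$ and $g=f-\bar f$. By \eqref{eq:equivariant},
$$\mathcal L_Y\omega=dd^cg,\qquad \mathcal L_Y\rho=dd^c\Delta g .$$
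The one-jet of $g$ vanishes at $b$. So $\mathcal L_Y\omega$ is horizontal along $X_b$, which implies that $[Y,u^\sharp]=0$ there for all $u$. We evaluate the two identities on horizontal lifts. Using \eqref{eq:jet} and $D'\bar f=0$, we find on $X_b$ that
$$[f,\gamma]=\Box g=-\tfrac{i}{2\pi}\Lambda Rf,\qquad [f,\Lambda\rho_\hor]=\Delta[f,\gamma]=[f,\Delta\gamma].$$

In particular $[f,\gamma-p\gamma]$ lies in $\g_b$. It is also orthogonal to $\g_b$, since $[f,\cdot]$ is self-adjoint, so it vanishes. Thus $\frac{i}{2\pi}\Lambda R=\ad(p\gamma)$. The same argument without contraction shows that $R$ takes values in $\ad\g$, so $\z$ is flat. Finally, write
$$\eta=(\Lambda\rho_\hor-\Delta\gamma)+2\Delta(\gamma-p\gamma)+2\Delta p\gamma .$$
The first two terms commute with $\g_b$, so their projections are central. Hence $\theta-Ap\gamma$ is central.
\end{proof}

The proposition determines the component $\theta_\s$. To control $\theta_\z$, we vary the metric. Time derivatives are taken in the fixed bundle $\g$.

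\begin{lemma}\label{lem:variation}
Let $h_t$ have curvature $\omega_t\in\K$, and suppose $\dot h_t=-s_th_t$, where $s_t$ is a section of the bundle $E$ defined by $\omega_t$.
\begin{enumerate}[(i)]
\item The flow of $-\Real v_s$ identifies the fibres at different times isometrically, and induces the covariant derivative $D_t=\partial_t-\frac12\ad s$ on $\g$. Hence the $L^2$-metric $\kappa$ on $\g$ satisfies $\kappa^{-1}\dot\kappa=-\ad s$.
\item We have $\partial_t\theta_\z=A\Box s_\z$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) On a fibre, $\dot\omega=dd^cs=\mathcal L_{\Real v_s}\omega$. The potential of a fixed element of $\g_b$ varies by $\dot f=v_f(s)=\bar v_s(f)$. Therefore $(\partial_t-\Real v_s)f=-\frac12[s,f]$. The last claim follows because $D_t$ is unitary.

(ii) The identities $\fint\theta f=\fint\eta f$, for $f\in\g_b$, define $\theta$ for any relatively K\"ahler form. So both sides of (ii) depend linearly and locally on $s$. Near a point $b$, write $s=\Real f+g$, with $f$ holomorphic and $g$ having vanishing one-jet at $b$.

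The variation $\Real f$ is induced by holomorphic automorphisms generated by $f$. These act on $\theta$ through the adjoint action, so they fix $\theta_\z$. Also $\Box\Real f_\z=0$, because $\z$ is flat.

The variation $g$ changes $\omega$ by $dd^cg$ and $\rho$ by $dd^c\Delta g$. Along $X_b$ it does not change the fibre metric or the horizontal distribution. By \eqref{eq:jet}, it changes $\eta$ by $2\Delta\Box g$, and hence changes $\theta(b)$ by $A\Box g$.
\end{proof}

\section{A Harder--Narasimhan theory for fibrations}\label{sec:HN}

In this section we construct degenerations and metrics which will show that our lower bounds are sharp. Both come from the bundle $\g$.

\subsection{The Harder--Narasimhan potential}
Let $F^\mu\subset\s$ be the largest subsheaf all of whose Harder--Narasimhan slopes are at least $\mu$. These are subbundles over a Zariski open set $B'$ whose complement has codimension at least two. The next lemma is the canonical reduction of \cite{AB,AAB}, adapted to our bundle of Lie algebras.

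\begin{lemma}
Let $\s_\mu$ be the orthogonal complement of $F^{>\mu}$ in $F^\mu$. There is a unique real section $\nu$ of $\s$ over $B'$ such that $\ad\nu=\mu$ on each $\s_\mu$.
\end{lemma}

\begin{proof}
Tensor products of semistable sheaves are semistable \cite[Theorem 3.1.4]{HL}, so $[F^\lambda,F^\mu]\subset F^{\lambda+\mu}$. The holomorphic form $\fint fg$ identifies $\s$ with its dual, so the annihilator of $F^{>\mu}$ is $F^{-\mu}$. Hence $\s_\mu=F^\mu\cap\overline{F^{-\mu}}$, and $[\s_\lambda,\s_\mu]\subset\s_{\lambda+\mu}$. The grading operator is thus a self-adjoint derivation of a semisimple algebra.
\end{proof}

\begin{definition}
Let $\zeta$ be the $L^2(B)$-projection of $\theta_\z$ onto the parallel sections of $\z$. The \emph{Harder--Narasimhan potential} is $\xi=A\nu+\zeta$.
\end{definition}

Fix $o\in B'\cap B^\circ$. Let $K$ be the compact connected group of Hamiltonian isometries of $X_o$, whose Lie algebra is $iE_o$. We call $x\in E_b$ \emph{integral} if the flow of $2\pi i(v_x-\bar v_x)$ is the identity at time one, and \emph{rational} if a positive integer multiple of $x$ is integral. These notions depend only on the symplectic form.

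An integral $x$ generates a $\C^*$-action on $(X_b,H_b^k)$ for some $k$, since Duistermaat--Heckman measures have rational mean. The numbers $\langle x,x\rangle$ and $\langle Ax,x\rangle$ are then rational, as they are computed by equivariant intersection numbers; see \eqref{eq:Q}.

We call a map $E_b\to E_{b'}$ \emph{admissible} if it is an isomorphism induced by a symplectomorphism and intertwines $A$. Parallel transport is admissible. Let $\Gamma$ be the group of admissible automorphisms of $E_o$. It preserves the bracket, the inner product, and the lattice of integral elements of the centre. So it contains $\Ad K$ with finite index, and is compact. Any $\Gamma$-invariant function on $E_o$, such as $\|\cdot\|_q$ or $|\cdot|_r^*$, defines a function on every fibre of $E$.

In a local admissible frame, $\zeta$ is constant. The eigenvalues of $\ad\nu$ are constant, and only finitely many $K$-orbits in $\s_o\cap E_o$ have given eigenvalues. Since $B'$ is connected, it is therefore covered by smooth admissible frames in which $\xi$ is the constant $\xi_o=\xi(o)$. We call these frames \emph{adapted}. Their transition functions lie in the stabiliser $\Gamma_\xi$ of $\xi_o$.

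\begin{lemma}\label{lem:rational}
The potential $\xi$ is rational. Its distribution on $X_b$ is independent of $b\in B'$, of $\omega\in\K$ and of $\omega_B$.
\end{lemma}

\begin{proof}
The components of $\nu$ in the simple ideals have rational adjoint eigenvalues, so they are rational. On a simple ideal, $A$ is the rational scalar $\langle Ax,x\rangle/\langle x,x\rangle$, for any non-zero integral $x$ in the ideal. So $A\nu$ is rational.

The real parallel sections of $\z$ are the invariants of the holonomy, so they form a rational subspace. An integral one, $x$, generates a product degeneration. By Lemma \ref{lem:futaki}, this has
\begin{equation}\label{eq:zeta}
\W_1=-\langle x,\zeta\rangle .
\end{equation}
Since $\W_1$ is rational, so is $\zeta$, and $\zeta$ does not depend on the metrics.

Another choice of $\omega$ gives a second grading $\nu'$ of the same filtration. Then $\nu'$ lies in $\nu+F^{>0}=\Ad(\exp F^{>0})\nu$. So the two potentials are conjugate in $\g_b$, and hence have the same moments. Independence of $b$ follows from the existence of adapted frames.
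\end{proof}

\subsection{The associated degenerations}
Let $\fa\subset E_o$ be the subspace fixed by $\Gamma_\xi$. It lies in the centre of the centraliser of $\xi_o$, which corresponds to a torus in $K$. It is a rational subspace, because $\Gamma_\xi$ preserves integral elements. Set
$$\fa^+=\{x\in\fa:\ \ad x\text{ has non-negative eigenvalues on }F^0_o\}.$$
This is a rational polyhedral cone. It contains $\xi_o$, since $A$ is a positive scalar on each simple ideal. For the same reason, $\xi_o$ and $\nu(o)$ have the same centraliser. Each $x\in\fa$ defines a section of $E$ over $B'$, constant in adapted frames, which we also call $x$.

\begin{proposition}\label{prop:degeneration}
Each integral $x\in\fa^+$ defines a normal degeneration $\X_x\in\Dg$. It is smooth over $B'\times\C$, and its fibre over $b\in B'$ is the product test configuration generated by $x(b)$. Moreover,
$$\|\X_x\|_q=\|x\|_q,\qquad \W_1(\X_x)=-\langle\xi_o,x\rangle .$$
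\end{proposition}

\begin{proof}
We first construct $\X_x$. In an adapted frame, $D''=\bar\partial+\ad a$ for a $(0,1)$-form $a$ with values in $\s_o$. The subbundles $F^\mu$ are constant in this frame and holomorphic, so $a$ takes values in $F_o^0$. Thus $D''x=[a,x]$ takes values in $F^0$.

For large and divisible $k$, the section $x$ acts on $V=\pi_*H^k$ with integer, hence constant, eigenvalues. Let $V^{\lambda}$ be the sum of the eigenspaces with eigenvalue at least $\lambda$. As $x\in\fa^+$, elements of $F^0$ preserve $V^\lambda$. If a local section $e$ satisfies $xe=\lambda e$, then
$$(x-\lambda)\bar\partial e=-(D''x)e$$
takes values in $V^\lambda$, and hence so does $\bar\partial e$. So the $V^\lambda$ are holomorphic subbundles over $B'$. They extend across codimension two to saturated subsheaves of $V$. Let $\E=\bigoplus_\lambda\tau^{-\lambda}V^\lambda$ be the Rees sheaf on $B\times\C$, and let $\X_x$ be the normalisation of the associated degeneration.

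Over $B'\times\C$, the eigenspaces of $x$ give a smooth bundle isomorphism $\E\cong V\times\C$, holomorphic along each $\{b\}\times\C$. Since $\tau^x$ preserves $X_b$, it identifies the closure of $X\times\C^*$ with $X_{B'}\times\C$. This closure is therefore a complex submanifold, submersive over $B'\times\C$, with the stated fibres. It follows that $\X_x\in\Dg$ and $\|\X_x\|_q=\|x\|_q$.

To compute the weight, take a general complete intersection curve $C\subset B'$, and let $X^0\to C$ be the central fibre of $(\X_x)_C$. We have identified $X^0$ with $X_C$ smoothly, and holomorphically on each polarised fibre. So $h$ induces an invariant fibrewise cscK form $\omega^0$ on $X^0$. Its bundle of potentials is $\g|_C$ as a smooth bundle, with the same $A$, but with a new connection $D^0$. The section $x$ generates the action on $X^0$, so it is holomorphic and real, and therefore $D^0$-parallel. Write $\theta^0=p(\eta(\omega^0))$. By \eqref{eq:restrict} and Lemma \ref{lem:futaki},
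$$\W_1(\X_x)=-n\fint_C\langle x_\z,\theta^0\rangle-n\fint_C\langle x_\s,\theta^0\rangle .$$

The section $x_\z$ is rational and parallel, and extends over $B$. A multiple of it generates a $\C^*$-action on $X$ which preserves the $V^\lambda$, and so acts on the flat family joining $X_C$ to $X^0$. Weight polynomials are constant in this family. Applying Lemma \ref{lem:futaki}, \eqref{eq:restrict} and \eqref{eq:zeta} to the resulting product degenerations, we obtain
$$n\fint_C\langle x_\z,\theta^0\rangle=\langle x,\zeta\rangle .$$

On each simple ideal there is a constant $c>0$ with $\langle y,Ay'\rangle=c\tr(\ad y\ad y')$ for real $y,y'$. Over $B'$, decompose $\s=\bigoplus\s(c,\lambda,\mu)$ according to $c$ and the eigenvalues $\lambda$ of $\ad x$ and $\mu$ of $\ad\nu$. The holomorphic structure of $F^\mu/F^{>\mu}$ is $\bar\partial+\ad a_0$, where $a_0$ is the component of $a$ commuting with $\nu$. As $a_0$ also commutes with $x$, each $\s(c,\lambda,\mu)$ is a holomorphic direct summand of $F^\mu/F^{>\mu}$ over $B'$. The splitting extends to the reflexive hull, which is semistable. So each non-zero summand has slope $\mu$.

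The bundles $\bigoplus_\mu\s(c,\lambda,\mu)|_C$ are $D^0$-parallel. Proposition \ref{prop:curvature} for $X^0$ and the Chern--Weil formula now give
$$n\fint_C\langle x_\s,\theta^0\rangle=\sum c\,\lambda\,\mu\rk\s(c,\lambda,\mu)=\langle x,A\nu\rangle .$$
Adding the two contributions proves the formula.
\end{proof}

\begin{remark}\label{rem:norm}
The $L^\infty$-norm in \cite{DS2} uses the weights on the whole central fibre, so it is at least our $\|\X\|_\infty$. The two agree for $\X_x$, since the weights of $\E$ all occur on the general fibre. Thus Theorem \ref{thm:main} holds with either definition.
\end{remark}

\subsection{The heat flow}
We use two results on a holomorphic bundle of degree zero over $(B,\omega_B)$. First, Donaldson's flow $\kappa^{-1}\dot\kappa=-\frac{i}{2\pi}\Lambda R_\kappa$ has a unique smooth solution for all time \cite{Do85}. Second, let $P_t$ act by $\mu$ on the $\kappa_t$-orthogonal complement of $F^{>\mu}$ in $F^\mu$. Then by \cite[Theorem 1]{jacob} (see also \cite{DW,sibley}),
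\begin{equation}\label{eq:jacob}
\big\|\tfrac{i}{2\pi}\Lambda R_{\kappa_t}-P_t\big\|_{L^2(\kappa_t)}\longrightarrow0 .
\end{equation}

\begin{proposition}\label{prop:flow}
From any $\omega\in\K$, the flow
$$\dot h=-(A^{-1}\theta)\,h$$
has a smooth solution with $\omega_t\in\K$ for all $t\geq0$. For each $\Gamma$-invariant convex function $\Psi:E_o\to\R$, the average $\fint_B\Psi(\theta_t)$ decreases to $\Psi(\xi_o)$, and $\sup_B\Psi(\theta_t)$ converges to $\Psi(\xi_o)$.
\end{proposition}

\begin{proof}
For $\sigma\in C^\infty(E)$, let $h_\sigma$ be the pullback of $h$ under the fibrewise time-one flow of $\Real v_\sigma$, lifted to $H$. Its curvature lies in $\K$. By Lemma \ref{lem:variation}, its $L^2$-metric on $\s$ is $\kappa_\sigma=\kappa(e^{-\ad\sigma}\cdot,\cdot)$. As $\sigma$ ranges over $E\cap\s$, these metrics form a closed subbundle of the bundle of hermitian metrics on $\s$, whose fibres are orbits of the adjoint group.

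By Proposition \ref{prop:curvature} applied to $h_\sigma$, the velocity of Donaldson's flow at $\kappa_\sigma$ is tangent to this subbundle. So that flow restricts to a strictly parabolic system for $\sigma$, which is solvable for a short time. By uniqueness and closedness, Donaldson's flow from $\kappa$ has the form $\kappa_{\sigma_t}$ for all time, with $\sigma_t\in C^\infty(E\cap\s)$.

Let $y_t$ solve $\dot y=\Box y$ in the flat bundle $\z$, with $y_0=\theta_\z$. Put $z_t=A^{-1}\int_0^ty$ and $h_t=h_{\sigma_t+z_t}$. This path is obtained from fibrewise automorphisms, so $\dot h=-sh$ for a real section $s$ of $\g$, and $s_\z=A^{-1}y$. Lemma \ref{lem:variation}(ii) gives $\partial_t\theta_\z=\Box y=\dot y$, so $\theta_\z=y$. Lemma \ref{lem:variation}(i) and Proposition \ref{prop:curvature} give $s_\s=A^{-1}\theta_\s$. Thus $h_t$ solves the flow.

Since $\dot R=D''D'(\kappa^{-1}\dot\kappa)$ and $\frac{i}{2\pi}\Lambda Rs=[s,s]=0$, we have $\partial_ts_\s=\Box s_\s$. Also $[s,\theta]=0$, so altogether
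$$D_t\theta=\partial_t\theta=\Box\theta .$$
Parallel transport for $D$ and for $D_t$ is admissible. So for smooth $\Psi$, convexity gives
$$(\partial_t-\Lambda dd^c)\Psi(\theta_t)\leq0 .$$
In particular $\fint_B\Psi(\theta_t)$ is non-increasing. Taking $\Psi=\|\cdot\|_2^2$, we also see that $\theta_t$ is uniformly bounded.

Let $\xi_t$ be the Harder--Narasimhan potential of $\omega_t$. By the continuity argument used to find adapted frames, $\xi_t(b)$ lies in the $\Gamma$-orbit of $\xi_o$ for all $t$ and all $b\in B'$. We have $y_t\to\zeta$, so \eqref{eq:jacob} gives $\|\theta_t-\xi_t\|_2\to0$. Hence $\fint_B\Psi(\theta_t)\to\Psi(\xi_o)$.

The heat kernel of $B$ converges uniformly to a constant at large times. So the maximum principle gives
$$\sup_B\Psi(\theta_{t+T})\leq\fint_B\Psi(\theta_t)+\varepsilon(T),$$
where $\varepsilon(T)\to0$ independently of $t$. This proves the last claim. A general $\Psi$ is a locally uniform limit of smooth invariant convex functions, by radial mollification.
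\end{proof}

\section{The sharp lower bound}\label{sec:bound}

It remains to bound the weight of an arbitrary degeneration. As in \cite{DS2}, following Hashimoto \cite{hashimoto}, we absorb the curvature of the base into a twisting form. We then use convexity of the twisted K-energy in place of Bergman kernels. This is what allows every exponent; compare \cite{hisamoto16,xia} for a single manifold.

\subsection{The twisted K-energy}
Let $(Y,\Omega)$ be a compact K\"ahler manifold, and let $\chi\geq0$ be a smooth closed $(1,1)$-form. For a potential $w$, let $\MA(w)$ be its normalised Monge--Amp\`ere measure. Let $\AM$ and $M_\chi$ be the functionals vanishing at $w=0$ with derivatives
$$\int\dot w\MA(w),\qquad -\int\dot w\,\big(S(\Omega_w)-\Lambda_{\Omega_w}\chi-\bar S_\chi\big)\MA(w),$$
where $\bar S_\chi$ is the average of $S-\Lambda_{\Omega_w}\chi$. For $1\leq q<\infty$, let $(\E^q,d_q)$ be the completion of the space of potentials for the $L^q$ path length metric. We use the following results.
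\begin{enumerate}[(a)]
\item The length of the weak geodesic joining two smooth potentials is their distance, and equals the $L^q$-norm of its initial velocity. The functional $\AM$ is continuous, and affine along geodesics. The space $\E^2$ is CAT(0). The quantity $d_2(w,w')^2$ is comparable to $\int|w-w'|^2(\MA(w)+\MA(w'))$, with constants depending only on $\dim Y$ \cite{Da15,Da17}.
\item The greatest lower semicontinuous extension of $M_\chi$ to $\E^q$ is convex along geodesics \cite{BB,BDL17}. Along a weak geodesic between smooth potentials, its initial slope is at least the formal derivative above \cite[Lemma 3.5]{BB}.
\item Along the ray defined by a smooth positive metric on a normal ample test configuration, the slope of $M_0$ at infinity is the non-Archimedean K-energy \cite[Theorem A]{BHJ19}. This is at most $\DF$ \cite[Section 7]{BHJ17}.
\end{enumerate}

We return to our fibration, with $\omega\in\K$ and $1<r<\infty$. Let $\mathcal N$ be the space of real $\psi\in C^\infty(X)$ which satisfy $p(\psi)=0$ and are supported over a compact subset of $B^\circ$.

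\begin{lemma}\label{lem:hahn}
We have $\inf_{\psi\in\mathcal N}\|\eta+\psi\|_r\leq\|\theta\|_r^*$.
\end{lemma}

\begin{proof}
By the Hahn--Banach theorem, the infimum equals $\fint_X\eta y$ for some $y$ which annihilates $\mathcal N$ and has $\|y\|_q\leq1$. Then $y|_{X_b}\in E_b$ for almost all $b$. So $\fint\eta y=\fint\theta y\leq\|\theta\|_r^*$, by H\"older's inequality on $B$.
\end{proof}

Fix $\psi\in\mathcal N$, with fibrewise mean $\psi_B$. The kernel of $\mathcal D^*\mathcal D$ has constant dimension over $B^\circ$, so there is a smooth $\phi$ with $-\mathcal D^*\mathcal D\phi=\psi-\psi_B$. By solving a Poisson equation and adding a large multiple of $\omega_B$, we find a K\"ahler form $\chi$ on $B$ for which $S(\omega_B)-\Lambda\chi-\psi_B$ is constant. Put $\Omega_j=j\omega_B+\omega+j^{-1}dd^c\phi$. By \eqref{eq:expansion}, there are constants $c_j$ with
\begin{equation}\label{eq:twisted}
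S(\Omega_j)-\Lambda_{\Omega_j}\chi=c_j+j^{-1}(\eta+\psi)+O(j^{-2}).
\end{equation}
From now on, the functionals and distances are those of $(X,\Omega_j)$.

\begin{lemma}\label{lem:energy}
For every $w\in\E^q$ with $\AM(w)=0$,
$$jM_\chi(w)\geq-\big(\|\eta+\psi\|_r+O(j^{-1})\big)\,d_q(0,w),$$
where the error is independent of $w$.
\end{lemma}

\begin{proof}
For smooth $w$, the geodesic from $0$ to $w$ has initial velocity of mean zero and $L^q$-norm $d_q(0,w)$. Apply (b), \eqref{eq:twisted} and H\"older's inequality. A continuous lower bound passes to the greatest lower semicontinuous extension, which gives the general case.
\end{proof}

\subsection{The ray of a degeneration}
Let $\X\in\Dg$ be normal. Embed $\X$ equivariantly in $\pr^M\times\C$ using $k(j_0L+\H)$, for suitable $j_0$ and $k$. Let $\beta=k^{-1}\omega_{FS}$, and let $u$ be the Hamiltonian of the action with respect to $\beta$.

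Restricting to the fibre over $\tau=e^{-t/2}$ gives hermitian metrics on $j_0L+H$, with curvature forms $\beta_t$. They determine potentials $\phi_t$ with
$$\Omega_j+dd^c\phi_t=(j-j_0)\omega_B+\beta_t ,$$
and $\dot\phi_t$ is the restriction of $u$. Put $w_t=\phi_t-\AM(\phi_t)$.

\begin{lemma}\label{lem:ray}
As $j\to\infty$, we have $\lim_t\AM(\phi_t)/t=O(j^{-1})$ and
$$\limsup_{t\to\infty}\frac{d_q(0,w_t)}{t}\leq\|\X\|_q+o(1),\qquad \lim_{t\to\infty}\frac{jM_\chi(w_t)}{t}\leq\W_1(\X)+o(1).$$
\end{lemma}

\begin{proof}
As $t\to\infty$, the fibres $\X_\tau$ converge as currents in $\pr^M\times B$ to the cycle $[\X_0]$. Let $m_j$ be the probability measure on this cycle proportional to $((j-j_0)\omega_B+\beta)^N$. It is within $O(j^{-1})$ of the measure proportional to $\omega_B^n\wedge\beta^m$. Over a general $b$, the function $u$ pushes $\beta^m$ forward to a multiple of the Duistermaat--Heckman measure of $\X_b$ \cite[Section 5]{Do05}. That measure has mean zero. So
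$$\bar u_j=\int u\,dm_j=\lim_t\AM(\phi_t)/t$$
is $O(j^{-1})$. The speed of the path $w_t$ tends to $\|u-\bar u_j\|_{L^q(m_j)}=\|\X\|_q+o(1)$, which bounds the distance.

By (c), the slope of $M_0$ is at most $j^{-1}\W_1(\X)+O(j^{-2})$. The derivative of $M_\chi-M_0$ converges to
$$\frac{N}{(jL+H)^N}\int_{[\X_0]}(u-\bar u_j)\,\chi\wedge\big((j-j_0)\omega_B+\beta\big)^{N-1}.$$
We have $\int_{[\X_0]}u\,\chi\wedge\omega_B^{n-1}\wedge\beta^m=0$, since $u$ has mean zero over general points of $B$. So the integral is $O(j^{n-2})$, and the displayed expression is $O(j^{-2})$.
\end{proof}

\begin{proposition}\label{prop:lower}
For all $\omega\in\K$, $\X\in\Dg$ and $1\leq r\leq\infty$,
$$-\W_1(\X)\leq\|\theta\|_r^*\,\|\X\|_q .$$
\end{proposition}

\begin{proof}
We may assume $\X$ is normal. For $1<r<\infty$, apply Lemma \ref{lem:energy} to $w_t$ and divide by $t$. Let $t\to\infty$ and then $j\to\infty$. Lemma \ref{lem:ray} gives $-\W_1(\X)\leq\|\eta+\psi\|_r\|\X\|_q$, and Lemma \ref{lem:hahn} gives the claim. The right hand side of the claim is continuous in $r\in[1,\infty]$, so the endpoints follow.
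\end{proof}

Taking the limit along the flow, we obtain in particular
\begin{equation}\label{eq:L2}
-\W_1(\X)\leq\|\xi\|_2\,\|\X\|_2 .
\end{equation}

\subsection{Uniqueness}
Suppose that $\xi\neq0$, and that $\X\in\Dg$ is normal, has positive norm, and achieves equality in \eqref{eq:L2}. Put $c=\|\X\|_2/\|\xi\|_2$. We first identify the general fibre, using the midpoint argument familiar from geometric invariant theory and from \cite{xia}.

\begin{lemma}\label{lem:generic}
The potential $c\xi$ is integral, and the natural birational map $\X\dashrightarrow\X_{c\xi}$ is an isomorphism over a dense Zariski open subset of $B$.
\end{lemma}

\begin{proof}
Let $\X'$ be the degeneration of an integral positive multiple of $\xi$. It also achieves equality in \eqref{eq:L2}. Form the rays $\phi_t$ and $\phi'_t$ of $\X$ and $\X'$, and rescale time in each so that the corresponding norm becomes one. Let $d_b$ be the $L^2$-distance on the fibre $X_b$, and put
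$$\delta=\fint_B\liminf_{t\to\infty}\ t^{-2}d_b(\phi_t,\phi'_t)^2 .$$
This depends only on the two families of hermitian metrics, and not on $\omega$, $\psi$ or $j$.

For large $j$, the measure $\MA(\phi_t)$ is at least half of the probability measure proportional to $\omega_B^n\wedge\beta_t^m$, and likewise for $\phi'_t$. Use the comparison in (a) on $X$ and on the fibres, together with Fatou's lemma and Lemma \ref{lem:ray}. We obtain a dimensional constant $e>0$ such that
$$\liminf_{t\to\infty}t^{-2}d_2(w_t,w'_t)^2\geq4e\delta-o(1)\qquad\text{as }j\to\infty.$$

Let $w''_t$ be the midpoint of $w_t$ and $w'_t$, so that $\AM(w_t'')=0$. The CAT(0) inequality and the convexity of $M_\chi$ give
$$\limsup_t t^{-2}d_2(0,w''_t)^2\leq1-e\delta+o(1),\qquad \limsup_t t^{-1}jM_\chi(w''_t)\leq-\|\xi\|_2+o(1).$$
By Lemma \ref{lem:energy}, $\|\xi\|_2^2\leq(1-e\delta)\|\eta+\psi\|_2^2$. By Lemma \ref{lem:hahn} and Proposition \ref{prop:flow}, the infimum of $\|\eta+\psi\|_2$ over $\omega$ and $\psi$ is at most $\|\xi\|_2$. Hence $\delta=0$.

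Now fix $\omega$. For general $b$, the fibre $\X_b$ is a product test configuration. After conjugating its one-parameter subgroup within the associated parabolic subgroup, it is generated by an integral $y\in E_b$. On $X_b$, the rays $\phi_t$ and $\phi_t'$ stay at bounded distance from the geodesic rays from $\omega_b$ generated by $y/\|y\|_2$ and $\xi(b)/\|\xi\|_2$. Distinct rays from one point of a CAT(0) space diverge linearly. So $y=c\xi(b)$ for almost every $b$. The birational map is thus an isomorphism on the fibres over a Zariski dense set of points, and hence over a Zariski open set.
\end{proof}

To treat divisors in $B$, we use the fact that normalising after a base change lowers the weight, as in \cite{LX}. Here the base change is made in two directions at once.

\begin{lemma}\label{lem:divisor}
No irreducible component of $\X_0$ maps onto a divisor in $B$.
\end{lemma}

\begin{proof}
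Suppose one does. Let $C$ be a general complete intersection curve of sufficiently high degree. By the Mehta--Ramanathan theorem \cite[Theorem 7.2.1]{HL}, the Harder--Narasimhan filtration of $\s$ restricts to that of $\s|_C$. Since $\pi_1(C)\to\pi_1(B)$ is surjective, $\z$ and $\z|_C$ have the same parallel sections. With \eqref{eq:restrict} and \eqref{eq:zeta}, this shows that the potential of $X_C$ is $\xi/n$. So $\X_C$ also achieves equality in \eqref{eq:L2}. We may therefore assume that $B$ is a curve, and that a component $Z$ of $\X_0$ maps to a point $b$.

Let $\tilde B\to B$ be a double cover branched at $b$, polarised by the pullback of $L$. Harder--Narasimhan filtrations are compatible with this pullback. So is $\zeta$, which depends only on the cohomology class of the $\z$-valued form $\theta_\z\,\omega_B$. Hence $X\times_B\tilde B$ has the same value of $\|\xi\|_2$.

Pull $\X$ back under the map $\tilde B\times\pr^1\to B\times\pr^1$ which is $\tau=\tilde\tau^2$ on the second factor. Let $\tilde\X$ be the normalisation, and let $f:\tilde\X\to\X$ be the induced map of degree four. Near a general point of $Z$, the fibre product is defined by
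$$\tilde z^2=z,\qquad\tilde\tau^2=\tau,$$
where $z$ is a coordinate centred at $b$. Both $z$ and $\tau$ vanish on the divisor $Z$. So over $Z$ the Jacobian of these equations has rank at most one, and the fibre product is singular along a divisor. Thus
$$K_{\tilde\X/\tilde B\times\pr^1}=f^*K_{\X/B\times\pr^1}-G,$$
where the conductor $G$ is effective and non-zero.

By Lemma \ref{lem:generic}, $G$ lies over finitely many points of $\tilde B\times\pr^1$. So $f^*\H$ is ample on $G$. Formula \eqref{eq:W1} now gives $\W_1(\tilde\X)<2\W_1(\X)$. On the other hand, $\tilde\X\in\Dg$ and $\|\tilde\X\|_2=2\|\X\|_2$. This contradicts \eqref{eq:L2} over $\tilde B$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Proposition \ref{prop:lower} shows that degenerations with $\W_1<0$ have positive norm. Together with Proposition \ref{prop:flow} for $\Psi=|\cdot|_r^*$, it gives
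$$\sup_{\X}\frac{-\W_1(\X)}{\|\X\|_q}\leq\inf_\omega\|\theta\|_r^*\leq|\xi_o|_r^* .$$
It remains to show that the supremum is at least $|\xi_o|^*_r$, and we may assume $\xi\neq0$.

Choose $y\in E_o$ with $\|y\|_q\leq1$ and $\langle\xi_o,y\rangle=|\xi_o|_r^*$. Averaging over $\Gamma_\xi$, we may assume $y\in\fa$. Choose a Cartan subalgebra containing $\fa$. Every root which vanishes on $\xi_o$ vanishes on $y$. If a root were positive on $\xi_o$ and negative on $y$, then reflecting $y$ in it would preserve $\|y\|_q$ and increase $\langle\xi_o,y\rangle$, which is impossible. So $y\in\fa^+$.

Rational points are dense in $\fa^+$, so there are integral $x_i\in\fa^+$ whose directions converge to that of $y$. By Proposition \ref{prop:degeneration},
\[
\frac{-\W_1(\X_{x_i})}{\|\X_{x_i}\|_q}=\frac{\langle\xi_o,x_i\rangle}{\|x_i\|_q}\longrightarrow\frac{\langle\xi_o,y\rangle}{\|y\|_q}\geq|\xi_o|_r^* .\qedhere
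\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:semistable}]
The previous proof shows that (i) holds if and only if $\xi=0$. By Proposition \ref{prop:flow} with $\Psi=\|\cdot\|_\infty$, and Lemma \ref{lem:rational}, the same is true of (ii).

Now $\xi=0$ if and only if $\nu=0$ and $\zeta=0$, and the first of these says that $\g$ is semistable. So (iii) implies $\xi=0$, by \eqref{eq:zeta}. Conversely, semistability forces $\W_1$ to vanish on product degenerations, since inverting the action reverses its sign.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:optimal}]
For $r=2$ the supremum is $\|\xi\|_2$. It is attained by $\X_{c\xi}$, by Lemma \ref{lem:rational} and Proposition \ref{prop:degeneration}.

The normalisation $\X$ of a maximiser is again a maximiser. Remove from $B$ the complement of $B'$ and the images of the components of $\X_0$ which do not dominate $B$. This is a set of codimension at least two, by Lemma \ref{lem:divisor}. Over what remains, Lemma \ref{lem:generic} shows that $\X\dashrightarrow\X_{c\xi}$ is an isomorphism in codimension one which identifies the relatively ample $\Q$-line bundles. Both varieties are normal, so it is an isomorphism.
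\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:convex}]
Apply Proposition \ref{prop:flow} with $\Psi(y)=\fint\Phi(y)$ and with $\Psi(y)=\|y\|_r$, starting from an arbitrary $\omega\in\K$. Monotonicity bounds the initial value from below by $\Psi(\xi_o)$, and the flow realises this value in the limit. By Lemma \ref{lem:rational}, it does not depend on $\omega$.

The two sides of \eqref{eq:DS} are therefore $\|\xi_o\|_1$ and $|\xi_o|_1^*$; see Remark \ref{rem:norm}. Suppose they are equal and $\xi\neq0$. Then some $y\in E_o$ equals $1$ on the non-empty open set $\{\xi_o>0\}$. The holomorphic vector field $v_y$ vanishes there, so $y$ is the constant $1$. This is impossible, as $y$ has mean zero.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:calabi}]
Use the given $\omega_B$, and choose $\omega\in\K$ with $\|\theta\|_2\leq\|\xi\|_2+\varepsilon$. Cutting off near $B\setminus B^\circ$, choose $\phi$ such that $\mathcal D^*\mathcal D\phi$ is within $\varepsilon$ of $\eta+\Lambda\alpha-\theta$ in $L^2$. By \eqref{eq:expansion}, the upper limit is at most $\|\xi\|_2+2\varepsilon$.

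For the lower limit we may assume $\xi\neq0$. Donaldson's inequality \cite{Do05} bounds $\|S(\Omega)-\bar S\|_2$ from below by $-\DF$ divided by the $L^2$-norm, for any test configuration. For $(\X_{c\xi},jL+\H)$ we have $\DF=-c\|\xi\|_2^2\,j^{-1}+O(j^{-2})$, and the norm tends to $c\|\xi\|_2$ as in Lemma \ref{lem:ray}. So the lower limit is at least $\|\xi\|_2$.
\end{proof}

\end{document}
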